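\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\htop}{h_{\mathrm{top}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Topological centralizers of surface diffeomorphisms]{Topological centralizers of surface\\ diffeomorphisms with positive entropy}
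\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a $C^{1+\alpha}$ surface diffeomorphism and $\mu$ an ergodic measure with positive entropy. We prove that every homeomorphism commuting with $f$ has a power that coincides with a power of $f$ on the support of $\mu$. If $\mu$ has full support, the centralizer of $f$ in the group of all homeomorphisms is virtually cyclic. This removes the differentiability of the commuting map from a theorem of Katok. The result comes from a statement on homoclinic classes that holds for every $C^1$ surface diffeomorphism and fails for bi-Lipschitz homeomorphisms. We prove the same statement for flows in dimension three, with singularities allowed.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

As an abstract dynamical system, a horseshoe has a very large group of symmetries, which contains free groups and free abelian groups of every finite rank \cite{BLR}. When the horseshoe belongs to a diffeomorphism $f$ of a surface $S$, the symmetries that come from the surface are described by the \emph{topological centralizer}
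\[
 Z(f)=\{g\in\operatorname{Homeo}(S): g\circ f=f\circ g\}.
\]
This group is an invariant of topological conjugacy. It is uncountable as soon as $f$ has a wandering open set. Our question is whether it can be large on the part of the surface that carries entropy. For instance, can $f$ be one generator of an action of $\Z^2$ by homeomorphisms that is free almost everywhere for a measure with positive entropy?

For smooth actions, Katok \cite{K96} showed that it cannot. In the form given by Franks \& Handel \cite[Proposition 1.3]{FH}, his theorem says that a $C^2$ surface diffeomorphism with positive entropy has virtually cyclic centralizer in any group of $C^2$ diffeomorphisms with ``full support of finite type'', such as the group of analytic diffeomorphisms. The proof uses the derivative of the commuting map $g$ in two places. First, $g$ sends a saddle to a saddle with the same eigenvalues, so saddles have finite orbits. Second, if $g$ fixes a saddle, then it acts linearly on the stable manifold. Both steps break down for homeomorphisms. A conjugacy can send a saddle to a non-hyperbolic periodic point, and such points can accumulate. Also, every orientation-preserving circle homeomorphism gives rise to a homeomorphism commuting with a contraction of the half-line.

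We show that the conclusion nevertheless holds for all commuting homeomorphisms. The eigenvalues are replaced by the way in which three periodic orbits link around a saddle, and the linear structure is replaced by the order of the homoclinic points along its invariant curves.

All manifolds are smooth, closed and connected, and they need not be orientable. All measures are $f$-invariant Borel probabilities. We write $\langle f\rangle$ for the group of powers of $f$.

\begin{mainthm}[\bf Commuting homeomorphisms]\label{thm:A}
Let $f$ be a $C^{1+\alpha}$ surface diffeomorphism, $\alpha>0$, and let $\mu$ be an ergodic measure with $h_\mu(f)>0$. Then:
\begin{enumerate}[\rm (1)]
\item There is $m\ge1$ such that every $g\in Z(f)$ satisfies $g^m=f^n$ on $\supp(\mu)$ for some $n\in\Z$. In particular, $g^m$ preserves $\mu$.
\item The group $\langle f\rangle$ is a direct factor of a finite index subgroup of $Z(f)$. The equation $g^k=f$ has a solution $g\in\operatorname{Homeo}(S)$ for only finitely many $k$.
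\item If $\mu$ has full support, then $\langle f\rangle$ has finite index in $Z(f)$.
\end{enumerate}
\end{mainthm}

By the variational principle, item (2) holds whenever $\htop(f)>0$. Item (3) applies to every ergodic area-preserving $C^{1+\alpha}$ diffeomorphism with nonzero Lyapunov exponents. These exist on all surfaces \cite{K79}.

The \emph{homoclinic class} of a saddle periodic orbit $\mathcal O$ is the closure of the set $W^s(\mathcal O)\pitchfork W^u(\mathcal O)$ of transverse intersections. It is \emph{nontrivial} if it is not reduced to $\mathcal O$. We deduce Theorem~\ref{thm:A} from the next result, which involves no measure and needs only one derivative.

\begin{mainthm}[\bf Symmetries of a homoclinic class]\label{thm:B}
Let $f$ be a $C^1$ surface diffeomorphism and let $H$ be a nontrivial homoclinic class. Then the subgroup
\[
 Z_H=\{g\in Z(f): g|_H=f^n|_H\text{ for some }n\in\Z\}
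\]
has finite index in $Z(f)$.
\end{mainthm}

The elements of $Z(f)$ are not assumed to preserve $H$. That $H$ has only finitely many images under $Z(f)$ is part of the conclusion. The theorem is false for bi-Lipschitz homeomorphisms of the sphere and for diffeomorphisms in dimension three (Remark~\ref{rem:sharp}). It does extend to flows in dimension three, for which homoclinic classes of saddle periodic orbits are defined in the same way.

\begin{mainthm}[\bf Three-dimensional flows]\label{thm:C}
Let $\varphi$ be the flow of a $C^1$ vector field on a three-manifold $M$, possibly with singularities, and let $H$ be a nontrivial homoclinic class. Let $Z(\varphi)$ be the group of homeomorphisms of $M$ commuting with every $\varphi^t$. Then the elements of $Z(\varphi)$ that coincide on $H$ with some $\varphi^t$ form a subgroup of finite index.
\end{mainthm}

We leave open whether full support can be replaced by topological transitivity of $f$ in Theorem~\ref{thm:A}(3).

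\subsection{Background and related results}
Most work on centralizers concerns Smale's question \cite{Smale} of whether a typical diffeomorphism commutes with no diffeomorphisms other than its powers. We mention Palis \& Yoccoz \cite{PY} for Axiom A systems, Bonatti, Crovisier \& Wilkinson \cite{BCW} for $C^1$-generic systems, and Rocha \& Varandas \cite{RV} for generic basic sets. Like Katok's theorem, these results assume that the commuting map is differentiable or at least Lipschitz.

The results on commuting homeomorphisms that we know of assume much more on $f$. Walters \cite{W} proved that $Z(f)$ is discrete when $f$ is expansive. Adler \& Palais \cite{AP} proved that a homeomorphism commuting with an ergodic toral automorphism is affine, which gives Theorem~\ref{thm:A}(3) for Anosov diffeomorphisms of $\T^2$. Petkovi\'c \cite{Pe} has recently studied perturbations of toral automorphisms with two-dimensional center. Rocha \cite{R} found an open set of Anosov diffeomorphisms of $\T^2$ with $Z(f)\neq\langle f\rangle$, so the finite index in our statements cannot be removed, even generically. Theorem~\ref{thm:B} is much easier for Kupka--Smale diffeomorphisms. The difficulty in the general case is that $f$ may have infinitely many points of a given period, and that stable and unstable curves may meet along Cantor sets or arcs.

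The proof draws on several known ideas. Nielsen classes relative to periodic orbits are a standard tool on surfaces, see Boyland \cite{Bo}. Small quadrilaterals with dynamically controlled sides appear in Buzzi, Crovisier \& Sarig \cite{BCS}. Crovisier, Garc\'ia-Sassi, Lima \& Tal \cite{CGLT} use the fact that a connected set leaving such a quadrilateral must meet a side, and Proposition~\ref{prop:nielsen} is a homological version of that crossing argument. Lemma~\ref{lem:SS} goes back to Shub \& Sullivan \cite{SS}, and its use for flows is the virtual period argument of Chow, Mallet-Paret \& Yorke \cite{CMY}. The division of the proof into a finite orbit step and a stabilizer step is Katok's.

\subsection{Outline of the proof}
Every nontrivial class contains a saddle $p$ whose four branches carry transverse homoclinic points (Section~\ref{sec:prelim}). Two homoclinic orbits on opposite branches produce three periodic orbits, which pass through the corners of a small quadrilateral around $p$. Up to homotopy, the dynamics identifies the sides of this quadrilateral in pairs. A parity count then shows that $p$ is alone in its Nielsen class relative to the three orbits. This property is invariant under $Z(f)$, and since $f$ is $C^1$ it prevents the images of $p$ from accumulating (Section~\ref{sec:finite}).

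The stabilizer of $p$ acts on the circle of orbits of an unstable branch. Each homoclinic orbit has a length, and we show that the stabilizer changes lengths by a uniformly bounded amount. Orbits of very different lengths therefore give disjoint closed invariant subsets of the circle. This forces a finite index subgroup to fix every transverse homoclinic orbit (Section~\ref{sec:B}). Theorem~\ref{thm:A} is deduced in Section~\ref{sec:A}, flows are treated in Section~\ref{sec:C}, and Section~\ref{sec:cons} gives two applications.

\section{Homoclinic classes and four-sided saddles}\label{sec:prelim}

We freely use the inclination lemma, the shadowing lemma, and the theorems of Grobman--Hartman and Birkhoff--Smale, all of which hold in class $C^1$, see \cite{KH}. The next theorem is the only place where more regularity is needed.

\begin{theorem}[Katok \cite{K80}, see also {\cite[Section 2]{BCS}}]\label{thm:katok}
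If $f$ is a $C^{1+\alpha}$ surface diffeomorphism, then the support of every ergodic measure with positive entropy is contained in a nontrivial homoclinic class.
\end{theorem}

The \emph{branches} of a saddle periodic point $p$ are the two open half-lines into which $p$ divides $W^u(p)$, and the two into which it divides $W^s(p)$.

\begin{definition}[\bf Four-sided saddle]
A saddle is \emph{four-sided} if each of its unstable branches has a transverse intersection with each of its stable branches.
\end{definition}

\begin{lemma}\label{lem:four}
Let $H$ be a nontrivial homoclinic class of a $C^1$ surface diffeomorphism $f$.
\begin{enumerate}[\rm (1)]
\item $H$ is the homoclinic class of the orbit of a four-sided saddle $p$.
\item If $U$ is an unstable branch and $V$ is a stable branch of $p$, then $\bigcup_{i\in\Z}f^i(U\pitchfork V)$ is dense in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
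(1) By the Birkhoff--Smale theorem, some iterate of $f$ has a locally maximal hyperbolic set $\Lambda$, conjugate to a full shift, that meets the orbit defining $H$. The orbit of every periodic point of $\Lambda$ has homoclinic class $H$.

Cover $\Lambda$ by finitely many small boxes with local product structure. In each box the local stable manifolds are linearly ordered, and distinct periodic points lie on distinct ones. Among three periodic points in a box, the middle one therefore has points of $\Lambda$ on both unstable branches. So only finitely many periodic points of $\Lambda$ have an unstable branch disjoint from $\Lambda$, and the same holds for stable branches. Choose a periodic point $p\in\Lambda$ whose four branches meet $\Lambda$.

Let $U$ and $V$ be an unstable and a stable branch of $p$, and take $x\in U\cap\Lambda$ and $y\in V\cap\Lambda$. Consider an iterate of $f$ that preserves $\Lambda$, $U$ and $V$. It is transitive on $\Lambda$, so it has an orbit segment in $\Lambda$ from a point close to $x$ to a point close to $y$. Shadowing the past of $x$, this segment and the future of $y$ gives a point of $\Lambda\cap U\cap V$. The intersection is transverse because $\Lambda$ is hyperbolic.

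\medskip
\noindent
(2) It suffices to approximate any $z\in W^u(p)\pitchfork W^s(f^i(p))$ by points of $U\pitchfork V$. Iterating $z$, we see that $W^u(f^{ji}(p))$ meets $W^s(f^{(j+1)i}(p))$ transversally for all $j$. By the inclination lemma, $W^u(f^i(p))$ meets $W^s(p)$ transversally. Hence every compact arc of $W^s(f^i(p))$ is a $C^1$ limit of arcs of $W^s(p)$. Since $U\pitchfork V\ne\emptyset$, every compact arc of $W^s(p)$ is a $C^1$ limit of arcs of $V$, and every compact arc of $W^u(p)$ is a $C^1$ limit of arcs of $U$. Transverse intersections persist under these approximations.
\end{proof}

\section{A finiteness theorem for saddles}\label{sec:finite}

In this section $f$ is a $C^1$ surface diffeomorphism and $p$ is a four-sided saddle of period $\pi$. We set $F=f^{2\pi}$, so that $F$ fixes $p$ and $DF(p)$ has positive eigenvalues.

Let $P$ be a finite $F$-invariant set. Two fixed points of $F$ outside $P$ are \emph{Nielsen equivalent relative to $P$} if they are joined by a path $\sigma$ in $S\setminus P$ such that $F\circ\sigma$ is homotopic to $\sigma$ in $S\setminus P$ with fixed endpoints.

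\begin{proposition}\label{prop:nielsen}
There is a finite $F$-invariant set $P$, disjoint from $\Fix(F)$, such that no fixed point $q\neq p$ of $F$ is Nielsen equivalent to $p$ relative to $P$.
\end{proposition}

\begin{proof}
By the Grobman--Hartman theorem there are continuous coordinates $(\xi,\eta)$ centered at $p$ in which
\[
 F(\xi,\eta)=(\lambda\xi,\lambda'\eta)\quad\text{on }D=(-1,1)^2,\qquad 0<\lambda'<1<\lambda.
\]
In particular $p$ is the only fixed point in $D$. Denote by $D_{\rm right},D_{\rm left},D_{\rm top},D_{\rm bottom}$ the parts of $D$ where $\xi>0$, $\xi<0$, $\eta>0$, $\eta<0$ respectively. For $z,z'\in D$, let $[z,z']$ be the straight segment in these coordinates.

\medskip
\noindent{\sc Step 1: three periodic orbits.}
Since $p$ is four-sided, there is a transverse homoclinic point $a$ on the branches containing the positive half-axes, and another one $b$ on the branches containing the negative half-axes. Fix $r\geq1$ such that $F^j(a)$ and $F^j(b)$ lie on these half-axes, inside $(-\frac12,\frac12)^2$, for all $|j|\ge r$. Fix open disks $\Delta_a\ni a$ and $\Delta_b\ni b$, disjoint from $\Fix(F)$, such that
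\[
 F^{r}(\Delta_a)\subset D_{\rm top},\quad F^{-r}(\Delta_a)\subset D_{\rm right},\quad
 F^{r}(\Delta_b)\subset D_{\rm bottom},\quad F^{-r}(\Delta_b)\subset D_{\rm left}.
\]

The point $p$ and the $F$-orbits of $a$ and $b$ form a compact hyperbolic set. For $N>r$, consider the orbit segments $A=(F^j(a))_{-N\le j<N}$ and $B=(F^j(b))_{-N\le j<N}$. Repeating periodically $A$, or $B$, or $AB$, we get three pseudo-orbits whose jumps tend to zero as $N\to\infty$. For large $N$, the shadowing lemma gives points $a_1,a_2\in\Delta_a$ and $b_1,b_2\in\Delta_b$ such that:
\begin{enumerate}[$\circ$]
\item $F^{2N}$ fixes $a_1$ and $b_1$, and exchanges $a_2$ and $b_2$;
\item the images of these four points by $F^j$ lie in $D$ for $r\le|j|\le N$.
\end{enumerate}
Let $P$ be the union of their $F$-orbits. It contains no fixed point. On $D$ the map $F$ preserves the signs of both coordinates. Hence, for $i=1,2$ and $r\le j\le N$,
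\begin{equation}\label{eq:halves}
 F^j(a_i)\in D_{\rm top},\quad F^{-j}(a_i)\in D_{\rm right},\quad
 F^j(b_i)\in D_{\rm bottom},\quad F^{-j}(b_i)\in D_{\rm left}.
\end{equation}

\medskip
\noindent{\sc Step 2: the quadrilateral.}
By \eqref{eq:halves}, the points
\begin{align*}
 z_1&=F^N(a_1)=F^{-N}(a_1), & z_2&=F^N(a_2)=F^{-N}(b_2),\\
 z_3&=F^N(b_1)=F^{-N}(b_1), & z_4&=F^N(b_2)=F^{-N}(a_2)
\end{align*}
lie in the first, second, third and fourth open quadrants respectively. They are the corners of a quadrilateral $Q\subset D$ that is star-shaped about $p$ and contains $p$ in its interior.

\medskip
\noindent{\sc Step 3: a parity count.}
Suppose that a path $\sigma$ gives a Nielsen equivalence relative to $P$ between $p$ and a fixed point $q\ne p$. We use the intersection pairing
\[
 H_1(S\setminus P,\{p,q\};\Z/2)\times H_1(S\setminus\{p,q\},P;\Z/2)\longrightarrow\Z/2,
\]
which is invariant under $F$. For a path $\beta$ in $S\setminus\{p,q\}$ with endpoints in $P$, put $\iota(\beta)=\sigma\cdot\beta$. Since $F\circ\sigma$ is homotopic to $\sigma$,
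\begin{equation}\label{eq:inv}
 \iota(F\circ\beta)=(F\circ\sigma)\cdot(F\circ\beta)=\iota(\beta).
\end{equation}

Let $\beta$ be a path from $a_1$ to $a_2$ in $\Delta_a$. The set $D_{\rm top}$ is convex and contains no fixed point, and $F^r\circ\beta$ is homotopic inside it to $[F^r(a_1),F^r(a_2)]$. For $r\le j<N$, the map $F$ sends the segment $[F^j(a_1),F^j(a_2)]\subset D_{\rm top}$ onto $[F^{j+1}(a_1),F^{j+1}(a_2)]$. So \eqref{eq:inv} gives $\iota(\beta)=\iota([z_1,z_2])$. The same argument for negative iterates, inside $D_{\rm right}$, gives $\iota(\beta)=\iota([z_1,z_4])$. Repeating this with a path from $b_1$ to $b_2$ in $\Delta_b$, we obtain
\[
 \iota([z_1,z_2])=\iota([z_1,z_4]),\qquad \iota([z_3,z_4])=\iota([z_3,z_2]).
\]
Adding the four sides, $\sigma\cdot\partial Q=0$. But $\sigma$ starts in the interior of $Q$ and ends at $q\notin D$, so $\sigma\cdot\partial Q=1$, a contradiction.
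\end{proof}

The next lemma holds in any dimension.

\begin{lemma}\label{lem:SS}
Let $h$ be a $C^1$ diffeomorphism and $k\geq1$. If a fixed point $x$ of $h$ lies in the closure of $\Fix(h^k)\setminus\Fix(h)$, then $Dh(x)$ has an eigenvalue $\zeta\ne1$ with $\zeta^k=1$.
\end{lemma}

\begin{proof}
Let $x_n\to x$ with $h^k(x_n)=x_n\neq h(x_n)$, and work in a chart. Put $\delta_n=|h(x_n)-x_n|$ and $L=Dh(x)$. Along a subsequence, $(h(x_n)-x_n)/\delta_n$ converges to a unit vector $w$. Since $h$ is $C^1$, we have $(h^{j+1}(x_n)-h^j(x_n))/\delta_n\to L^jw$ for each $j$. Summing over $0\le j<k$ gives $(I+L+\dots+L^{k-1})w=0$. So some eigenvalue of $L$ is a root of $1+\zeta+\dots+\zeta^{k-1}$.
\end{proof}

\begin{theorem}\label{thm:finite}
The orbit of a four-sided saddle under $Z(f)$ is finite.
\end{theorem}

\begin{proof}
Otherwise there are $g_n\in Z(f)$ such that the points $p_n=g_n(p)$ are distinct and converge to a point $x$. All these points are fixed by $f^\pi$. Since $x$ is not isolated in $\Fix(F)$, one eigenvalue of $DF(x)$ equals $1$. The other is positive, because $DF(x)=(Df^\pi(x))^2$ has positive determinant.

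Let $P$ be given by Proposition~\ref{prop:nielsen}, and choose $k$ with $P\subset\Fix(F^k)\setminus\Fix(F)$. By Lemma~\ref{lem:SS}, some open disk $W\ni x$ is disjoint from $\Fix(F^k)\setminus\Fix(F)$. This set is invariant under $Z(f)$, so $W$ is disjoint from every $g_n(P)$.

Take an open disk $W'\ni x$ with $W'\cup F(W')\subset W$, and a path $\sigma$ in $W'$ joining two distinct points $p_n$ and $p_{n'}$. Then $F\circ\sigma$ is homotopic to $\sigma$ in $W$ with fixed endpoints. Applying $g_n^{-1}$, we find that $p$ is Nielsen equivalent relative to $P$ to the fixed point $g_n^{-1}(p_{n'})\ne p$. This contradicts the choice of $P$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

We start with a lemma on group actions on the circle $\T=\R/\Z$. Given a function $\ell:E\to\R$ defined on a subset $E\subset\T$, call a point of $\T$ a \emph{pole} of $\ell$ if it is the limit of a sequence $a_n\in E$ with $\ell(a_n)\to+\infty$.

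\begin{lemma}\label{lem:circle}
Let a group $G$ act on $\T$ by orientation-preserving homeomorphisms, let $E\subset\T$ be invariant, and let $\ell:E\to\R$. Assume that:
\begin{enumerate}[\rm (i)]
\item $\ell^{-1}(I)$ is closed in $\T$ for every compact interval $I$;
\item there is $C$ such that $|\ell(ga)-\ell(a)|\le C$ for all $g\in G$ and $a\in E$.
\end{enumerate}
Then some finite index subgroup of $G$ fixes every pole of $\ell$.
\end{lemma}

\begin{proof}
We may assume that there is a pole, so that $\ell$ is unbounded. By (i) and (ii), the closure of the orbit of $a\in E$ is contained in $\ell^{-1}([\ell(a)-C,\ell(a)+C])$. Therefore, for $a,a'\in E$,
\begin{equation}\label{eq:disjoint}
 |\ell(a)-\ell(a')|>2C\quad\Longrightarrow\quad \overline{Ga}\cap\overline{Ga'}=\emptyset .
\end{equation}
In particular there are two disjoint nonempty compact invariant sets $K_1,K_2$. The components of $\T\setminus(K_1\cup K_2)$ with one endpoint in each of these sets form a nonempty finite family, which $G$ permutes. Let $G_1$ be the kernel of this permutation action. It has finite index, and the set $\Fix(G_1)$ of its common fixed points is nonempty.

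Let $J$ be a component of $\T\setminus\Fix(G_1)$. The group $G_1$ acts on $J$ by increasing homeomorphisms. The supremum of any orbit in $J$ is fixed by $G_1$, so it is the right endpoint of $J$. Thus the orbit closures of any two points of $E\cap J$ intersect, and \eqref{eq:disjoint} shows that $\ell$ is bounded on $E\cap J$. Hence $J$ contains no pole.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $p$ be a four-sided saddle given by Lemma~\ref{lem:four}, and let $F=f^{2\pi}$ as before.

\medskip
\noindent{\sc Step 1: the action on the branches.}
Suppose that $g\in Z(f)$ fixes $p$. Then $g$ preserves $W^u(p)$. For small $\varepsilon$, the set $W^u_\varepsilon(p)$ of points whose backward $F$-orbit stays $\varepsilon$-close to $p$ is a neighborhood of $p$ in an embedded arc of $W^u(p)$. By continuity, $g(W^u_\delta(p))\subset W^u_\varepsilon(p)$ for small $\delta$. Since $g=F^n\circ g\circ F^{-n}$, it follows that $g$ is a homeomorphism of $W^u(p)$ for its topology as a line. The same holds for $W^s(p)$. By Theorem~\ref{thm:finite}, the group $G$ of elements of $Z(f)$ that fix $p$ and preserve each branch has finite index in $Z(f)$.

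Fix an unstable branch $U$ and a stable branch $V$. Parametrize them by homeomorphisms $u:\R\to U$ and $v:\R\to V$ (again for their topologies as lines) such that
\[
 F(u(a))=u(a+1),\qquad F(v(b))=v(b-1).
\]
Both parametrizations tend to $p$ at $-\infty$. Each $g\in G$ defines increasing homeomorphisms $g_u,g_s$ of $\R$ by
\[
 g(u(a))=u(g_u(a)),\qquad g(v(b))=v(g_s(b)).
\]
They commute with integer translations. In particular $g\mapsto g_u$ induces an action of $G$ on $\T$.

\medskip
\noindent{\sc Step 2: the length of a homoclinic orbit.}
Let $E=u^{-1}(V)$. For $a\in E$ there is a unique $b$ with $u(a)=v(b)$, and we put
\[
 \ell(a)=a+b.
\]
No transversality is required here. The set $E$ and the function $\ell$ are invariant under integer translations, so they descend to $\T$. The set $E$ is also invariant under $G$.

Condition (i) of Lemma~\ref{lem:circle} holds. Indeed, let $u(a_n)=v(b_n)$ with $a_n\to a$ and $a_n+b_n\in I$. A subsequence of $b_n$ converges to some $b$, and then $u(a)=v(b)$ and $a+b\in I$.

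The function $\ell$ is bounded below. Indeed, the local invariant manifolds of $p$ meet only at $p$, so $u((-\infty,c])$ and $v((-\infty,c])$ are disjoint for some $c$. Given $u(a)=v(b)$, choose $n\in\Z$ with $a+n\in(c-1,c]$. From $u(a+n)=v(b-n)$ we get $b-n>c$, hence $\ell(a)>2c-1$.

\medskip
\noindent{\sc Step 3: lengths are almost invariant.}
Recall that an increasing homeomorphism $\psi$ of $\R$ commuting with integer translations has a translation number $\tau(\psi)$, and that $|\psi^n(a)-a-n\tau(\psi)|\le1$ for all $a\in\R$ and $n\in\Z$. If $u(a)=v(b)$ and $g\in G$, then $\ell(g_u^n(a))=g_u^n(a)+g_s^n(b)$. Therefore
\[
 \bigl|\ell(g_u^n(a))-\ell(a)-n\bigl(\tau(g_u)+\tau(g_s)\bigr)\bigr|\le2\qquad\text{for all }n\in\Z.
\]
Since $E\neq\emptyset$ and $\ell$ is bounded below, we must have $\tau(g_u)+\tau(g_s)=0$. The case $n=1$ now gives condition (ii) of Lemma~\ref{lem:circle}, with $C=2$.

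\medskip
\noindent{\sc Step 4: conclusion.}
Let $z=u(a)=v(b)$ be a transverse intersection, and let $I=v([b-1,b+1])$. By the inclination lemma, $F^{-n}(I)$ contains arcs that converge to $I$ in the $C^1$ topology. They meet $U$ at points $u(a_n)=v(b_n)$ with $a_n\to a$ and $b_n\ge b-1+n$. So $a$ is a pole of $\ell$.

By Lemma~\ref{lem:circle}, there is a finite index subgroup $G_1$ of $G$ such that $g_u(a)-a\in\Z$ whenever $g\in G_1$ and $u(a)\in U\pitchfork V$. This integer equals $\tau(g_u)$, so it does not depend on $a$. Hence $g=F^{\tau(g_u)}$ on $U\pitchfork V$. Both maps are continuous and commute with $f$, so they agree on $H$ by Lemma~\ref{lem:four}(2). Thus $G_1\subset Z_H$, and $Z_H$ has finite index in $Z(f)$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

By Theorem~\ref{thm:katok}, $\supp(\mu)$ is contained in a nontrivial homoclinic class $H$. Let $d$ be the index of $Z_H$ in $Z(f)$, which is finite by Theorem~\ref{thm:B}.

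\medskip
\noindent
(1) Every $g\in Z(f)$ has a power $g^j\in Z_H$ with $1\le j\le d$. So we can take $m=d!$.

\medskip
\noindent
(2) Let $N_H$ be the group of elements of $Z(f)$ that fix $H$ pointwise. Since $f$ is central and $f|_H$ has infinite order, $Z_H=\langle f\rangle\times N_H$. The projection $Z_H\to\langle f\rangle\simeq\Z$ has a transfer homomorphism $\theta:Z(f)\to\Z$, and $\theta(f)=d$ because $f$ is central. If $g^k=f$, then $g\in Z(f)$ and $k\,\theta(g)=d$. So $k$ divides $d$.

\medskip
\noindent
(3) In this case $H=S$, so $Z_H=\langle f\rangle$. \qed

\begin{remark}[Sharpness]\label{rem:sharp}
The regularity of $f$ cannot be lowered to bi-Lipschitz. On the Riemann sphere, let $g(z)=2z$, and let $h$ be a smooth diffeomorphism that is supported in $\{1<|z|<2\}$ and has a horseshoe. Define $f=g^n\circ h\circ g^{-n}$ on $\{2^n\le|z|\le2^{n+1}\}$ for $n\in\Z$, and let $f$ fix $0$ and $\infty$. Then $f$ is bi-Lipschitz, is smooth outside two points, and commutes with $g$. The images of the horseshoe under the powers of $g$ are pairwise disjoint, so the conclusions of Theorem~\ref{thm:A}(1) and Theorem~\ref{thm:B} fail. The dimension cannot be raised either, since there are hyperbolic automorphisms of $\T^3$ whose centralizer contains $\Z^2$.
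\end{remark}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

The proof has the same steps as that of Theorem~\ref{thm:B}, with homology of periodic orbits in place of Nielsen equivalence. In this section, the period of a periodic orbit is its minimal period. It is preserved by $Z(\varphi)$.

If a saddle periodic orbit $\gamma$ has positive multipliers, then it divides each of $W^u(\gamma)$ and $W^s(\gamma)$ into two invariant cylinders. We call them its branches, and define four-sided orbits as before.

\begin{lemma}\label{lem:flow-four}
$H$ is the homoclinic class of a four-sided periodic orbit $\gamma$ with positive multipliers. The transverse intersections of any unstable branch with any stable branch are dense in $H$.
\end{lemma}

\begin{proof}
By the Birkhoff--Smale theorem, the orbit defining $H$ lies in a locally maximal hyperbolic set $\Lambda$ that is the suspension of an infinite irreducible subshift of finite type. Orient the stable and unstable directions continuously over this Cantor cross-section. After recoding, each transition either preserves or reverses each of the two orientations. Let $w_1,w_2$ be distinct first return loops at some symbol. The words $w_1^2w_2^{2j}$, $j\ge1$, are primitive and use each transition an even number of times. So they code infinitely many periodic orbits with positive multipliers. The proof of Lemma~\ref{lem:four}(1), with boxes taken in local cross-sections, shows that all but finitely many of them are four-sided. The density statement follows from the inclination lemma, as in Lemma~\ref{lem:four}(2).
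\end{proof}

Fix such an orbit $\gamma$, with period $T$, and a point $p\in\gamma$.

\begin{lemma}\label{lem:flow-link}
For every $L\ge T$ there is a union $P$ of three periodic orbits with periods larger than $L$ such that no periodic orbit $\gamma'\ne\gamma$ of period $T$ is homologous to $\gamma$ modulo $2$ in $M\setminus P$.
\end{lemma}

\begin{proof}
Take a small cross-section meeting $\gamma$ only at $p$, and continuous coordinates in which the Poincar\'e map is linear on a square $D$. As in Proposition~\ref{prop:nielsen}, choose transverse homoclinic points $a$ and $b$ on the positive and on the negative branches respectively. Let $K$ be the union of $\gamma$ and the orbits of $a$ and $b$. Since $\gamma$ is hyperbolic, $\Fix(\varphi^T)\setminus\gamma$ is compact. Its complement $W$ is an open neighborhood of $K$. We take $D$ so small that the orbit of each of its points stays in $W$ until its first return to the section.

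Choose a small transverse disk $\Delta_a$ at $a$. The flow carries it, through $W\setminus\gamma$, forward into $D_{\rm top}$ and backward into $D_{\rm right}$. Choose $\Delta_b$ likewise for $D_{\rm bottom}$ and $D_{\rm left}$. The shadowing lemma gives three periodic orbits with itineraries $A$, $B$ and $AB$, which turn $N$ times around $\gamma$ before and after each homoclinic excursion. Their periods exceed $L$ when $N$ is large. Let $P$ be their union. As in Steps 1 and 2 of Proposition~\ref{prop:nielsen}, we get points $a_1,a_2\in\Delta_a$ and $b_1,b_2\in\Delta_b$ of $P$, and a quadrilateral $Q\subset D$ around $p$ with corners $z_1,\dots,z_4\in P$.

Take a path from $a_1$ to $a_2$ in $\Delta_a$. Push it forward along the flow into $D_{\rm top}$, straighten it there with fixed endpoints, and then push the resulting segment along the flow until it becomes $[z_1,z_2]$. In the same way, push the path backward until it becomes $[z_1,z_4]$. These motions sweep out a singular $2$-chain $R_a$ in $W\setminus\gamma$ whose boundary modulo $2$ is $[z_1,z_2]+[z_1,z_4]$ plus a chain in $P$. Starting from $\Delta_b$, we get a chain $R_b$ in $W\setminus\gamma$ whose boundary is $[z_3,z_4]+[z_3,z_2]$ plus a chain in $P$.

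Thus $\Pi=Q+R_a+R_b$ defines a class in $H_2(M,P;\Z/2)$, which pairs by intersection with $H_1(M\setminus P;\Z/2)$. The chain $\Pi$ meets $\gamma$ only at $p$, where $Q$ is transverse to the flow, so $\Pi\cdot\gamma=1$. Any other periodic orbit $\gamma'$ of period $T$ is disjoint from $W$, so $\Pi\cdot\gamma'=0$.
\end{proof}

\begin{lemma}\label{lem:virtual}
Let $x$ be a singularity or a periodic point. There is $L>0$ such that, for each $T'>L$, the point $x$ is not in the closure of the union of the periodic orbits of period $T'$.
\end{lemma}

\begin{proof}
Suppose that $x$ is a limit of points $y_n$ of period $T'$. We first show that $T'$ is an integer multiple of a number $T_0>0$ that depends only on $x$ and satisfies $\varphi^{T_0}(x)=x$. If $x$ is periodic, let $T_0$ be its period. If $x$ is a singularity, Lemma~\ref{lem:SS} with $h=\varphi^{T'/2}$ and $k=2$ shows that $-1$ is an eigenvalue of $D\varphi^{T'/2}(x)$. So the linear part of the vector field at $x$ has eigenvalues $\pm i\omega$, with $\omega>0$ and $\omega T'\in2\pi\Z$. In dimension three there is at most one such pair, and we take $T_0=2\pi/\omega$.

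Let $L$ be a positive integer multiple of $T_0$ such that no root of unity other than $1$ is an eigenvalue of $D\varphi^L(x)$. The points $y_n$ are fixed by a common power of $\varphi^L$. By Lemma~\ref{lem:SS}, they are fixed by $\varphi^L$ for large $n$. Hence $T'\le L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We first show that $\gamma$ has finitely many images under $Z(\varphi)$. Otherwise there are $g_n\in Z(\varphi)$ such that the orbits $\gamma_n=g_n(\gamma)$ are distinct and $g_n(p)$ converges to a point $x\in\Fix(\varphi^T)$. Take $L\geq T$ as in Lemma~\ref{lem:virtual}, and then $P$ as in Lemma~\ref{lem:flow-link}. The closure $Y$ of $\bigcup_n g_n(P)$ is invariant and does not contain $x$, so it is disjoint from the orbit of $x$. The loops $t\mapsto\varphi^t(g_n(p))$, $t\in[0,T]$, converge uniformly to a loop in that orbit. Hence, for large $n\neq n'$, the orbits $\gamma_n$ and $\gamma_{n'}$ are freely homotopic in $M\setminus Y$. Applying $g_n^{-1}$ contradicts Lemma~\ref{lem:flow-link}.

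Put $F=\varphi^T$. The strong manifolds $W^{uu}(p)$ and $W^{ss}(p)$ are the curves of points that converge to $p$ under backward and forward iteration of $F$. As in Section~\ref{sec:B}, an element of $Z(\varphi)$ fixing $p$ acts on them by homeomorphisms of the line. Let $G$ be the group of those elements that preserve the four half-lines. An element preserving $\gamma$ fixes $p$ after composition with some $\varphi^t$. So $G$ and the flow generate a finite index subgroup of $Z(\varphi)$.

Parametrize one half of $W^{uu}(p)$ by $u$ and one half of $W^{ss}(p)$ by $v$, and define $g_u,g_s$ for $g\in G$, exactly as in Section~\ref{sec:B}. Let $E$ be the set of $a\in\R$ such that
\begin{equation}\label{eq:flow-hom}
 \varphi^{tT}(u(a))=v(b)\quad\text{for some }b,t\in\R,
\end{equation}
and put $\ell(a)=a+b+t$. Two points of $W^{ss}(p)$ on the same orbit differ by a power of $F$. So the solutions of \eqref{eq:flow-hom} are the pairs $(b-n,t+n)$ with $n\in\Z$, and $\ell$ is well defined. Again $E$ and $\ell$ descend to $\T$.

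Since we can always take $t\in[0,1]$, condition (i) of Lemma~\ref{lem:circle} follows by compactness, as before. The function $\ell$ is bounded below, because $\varphi^{[0,T]}(u((-\infty,c]))$ and $v((-\infty,c])$ are disjoint for some $c$. Applying $g^n$ to \eqref{eq:flow-hom} gives $\ell(g_u^n(a))=g_u^n(a)+g_s^n(b)+t$, so Step 3 of Section~\ref{sec:B} yields condition (ii) with $C=2$.

Suppose that $a\in E$ corresponds to a transverse homoclinic orbit. The inclination lemma gives $a_n\in E$ converging to $a$ such that the orbit of $u(a_n)$ follows this homoclinic orbit, turns $n$ times around $\gamma$, and follows it again before entering the local stable manifold. Then $\ell(a_n)\to+\infty$, so $a$ is a pole. By Lemma~\ref{lem:circle}, every $g$ in a finite index subgroup of $G$ satisfies $g_u(a)=a+\tau(g_u)$, with $\tau(g_u)\in\Z$, for all such $a$. So $g=\varphi^{\tau(g_u)T}$ on the corresponding orbits, whose union is dense in $H$ by Lemma~\ref{lem:flow-four}.
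\end{proof}

\section{Entropy of commuting maps and nilpotent groups}\label{sec:cons}

The first application extends to homeomorphisms the statement on entropy in \cite[Proposition 1.3]{FH}.

\begin{corollary}\label{cor:entropy}
In the setting of Theorem~\ref{thm:B}, let $d$ be the index of $Z_H$ in $Z(f)$. For each $g\in Z(f)$, at least one of the following holds:
\begin{enumerate}[\rm (1)]
\item $g^j$ is the identity on $H$ for some $1\le j\le d$;
\item $\htop(g)\ge\htop(f|_H)/d>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $1\le j\le d$ and $n\in\Z$ with $g^j=f^n$ on $H$. If $n\ne0$, then $j\,\htop(g)\ge|n|\,\htop(f|_H)$. The right-hand side is positive because $H$ contains a horseshoe.
\end{proof}

The second application concerns groups in which $f$ need not be central.

\begin{corollary}\label{cor:nilpotent}
Let $f$ be a $C^{1+\alpha}$ surface diffeomorphism that has a mixing measure with positive entropy and full support. Then every nilpotent subgroup of $\operatorname{Homeo}(S)$ containing $f$ is virtually cyclic.
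\end{corollary}

\begin{proof}
Let $\Gamma$ be such a group. Subgroups of nilpotent groups are subnormal, so there is a chain $\langle f\rangle=\Gamma_0\lhd\Gamma_1\lhd\dots\lhd\Gamma_s=\Gamma$. We show by induction that $\langle f\rangle$ has finite index in $\Gamma_i$.

If this holds for $i$, then $\Gamma_i$ is finitely generated, so it has only finitely many subgroups with the same index as $\langle f\rangle$. Their intersection is $\langle f^k\rangle$ for some $k\ge1$. It is characteristic in $\Gamma_i$, hence normal in $\Gamma_{i+1}$. So a subgroup of index at most two in $\Gamma_{i+1}$ is contained in $Z(f^k)$. The measure is ergodic for $f^k$, so Theorem~\ref{thm:A}(3) shows that $\langle f^k\rangle$ has finite index in $Z(f^k)$, and therefore in $\Gamma_{i+1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} R.~L. Adler and R.~Palais, \emph{Homeomorphic conjugacy of automorphisms on the torus}, Proc. Amer. Math. Soc. \textbf{16} (1965).

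\bibitem{BCW} C.~Bonatti, S.~Crovisier and A.~Wilkinson, \emph{The $C^1$ generic diffeomorphism has trivial centralizer}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109} (2009).

\bibitem{Bo} P.~Boyland, \emph{Topological methods in surface dynamics}, Topology Appl. \textbf{58} (1994).

\bibitem{BLR} M.~Boyle, D.~Lind and D.~Rudolph, \emph{The automorphism group of a shift of finite type}, Trans. Amer. Math. Soc. \textbf{306} (1988).

\bibitem{BCS} J.~Buzzi, S.~Crovisier and O.~Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. (2) \textbf{195} (2022).

\bibitem{CMY} S.-N. Chow, J.~Mallet-Paret and J.~A. Yorke, \emph{A periodic orbit index which is a bifurcation invariant}, in Geometric Dynamics, Lecture Notes in Math. \textbf{1007}, Springer, 1983.

\bibitem{CGLT} S.~Crovisier, A.~Garc\'ia-Sassi, Y.~Lima and F.~Tal, \emph{Measures of maximal entropy for monotone factors of smooth surface diffeomorphisms}, arXiv:2611.07236.

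\bibitem{FH} J.~Franks and M.~Handel, \emph{Some virtually abelian subgroups of the group of analytic symplectic diffeomorphisms of $S^2$}, arXiv:1204.3961.

\bibitem{K79} A.~Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. (2) \textbf{110} (1979).

\bibitem{K80} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980).

\bibitem{K96} A.~Katok, \emph{Hyperbolic measures and commuting maps in low dimension}, Discrete Contin. Dynam. Systems \textbf{2} (1996).

\bibitem{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem{PY} J.~Palis and J.-C. Yoccoz, \emph{Rigidity of centralizers of diffeomorphisms}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989).

\bibitem{Pe} B.~Petkovi\'c, \emph{Topological centralizers of perturbations of ergodic toral automorphisms with two dimensional center}, arXiv:2608.22106.

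\bibitem{R} J.~Rocha, \emph{A note on the $C^0$-centralizer of an open class of bidimensional Anosov diffeomorphisms}, Aequationes Math. \textbf{76} (2008).

\bibitem{RV} J.~Rocha and P.~Varandas, \emph{The centralizer of $C^r$-generic diffeomorphisms at hyperbolic basic sets is trivial}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem{SS} M.~Shub and D.~Sullivan, \emph{A remark on the Lefschetz fixed point formula for differentiable maps}, Topology \textbf{13} (1974).

\bibitem{Smale} S.~Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer \textbf{20} (1998).

\bibitem{W} P.~Walters, \emph{Homeomorphisms with discrete centralizers and ergodic properties}, Math. Systems Theory \textbf{4} (1970).

\end{thebibliography}
\end{document}
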